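\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,mathtools,mathrsfs}
\usepackage[margin=1.05in]{geometry}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{mtheorem}{Theorem}
\renewcommand{\themtheorem}{\Alph{mtheorem}}
\newtheorem{mcorollary}[mtheorem]{Corollary}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\RR}{\mathbb R}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\MM}{\mathcal M}
\newcommand{\NN}{\mathcal N}
\newcommand{\E}{\mathcal E}
\newcommand{\JJ}{\mathcal J}
\newcommand{\VV}{\mathcal V}
\newcommand{\XX}{\mathcal X}
\newcommand{\LL}{\mathcal L}
\newcommand{\sA}{\mathsf A}
\newcommand{\sM}{\mathsf M}
\newcommand{\ddc}{dd^c}
\newcommand{\hr}{\widehat r}
\newcommand{\eps}{\varepsilon}
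\newcommand{\euc}{\omega_{\mathrm{euc}}}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\MA}{MA}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\av}{av}

\title{Scalar-flat ALE K\"ahler metrics and K-stability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a Yau--Tian--Donaldson correspondence for asymptotically
locally Euclidean (ALE) K\"ahler metrics on resolutions of
$\CC^n/\Gamma$. For $n\geq3$ this covers every ALE K\"ahler manifold.
A K\"ahler class contains a scalar-flat ALE metric if and only if it
satisfies a uniform stability condition on the valuations centered in
the exceptional set, and if and only if it contains an ALE metric of
nonnegative scalar curvature. For rational classes, these conditions
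are also equivalent to uniform K-stability for compactly supported test
configurations and to coercivity of the relative Mabuchi functional.
For $n=2$ the criterion involves only the dual graph of the exceptional
curves, their self-intersections and their areas. We use it to find
all resolutions of $\CC^2/\Gamma$ on which every K\"ahler class contains
a scalar-flat ALE metric.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $\Gamma\subset U(n)$, $n\geq2$, be a finite group whose action on
$\CC^n\setminus\{0\}$ is free, and put $Y=\CC^n/\Gamma$. Let
$\pi:X\to Y$ be a projective birational morphism with $X$ smooth. We
assume that the set $\Sigma$ of points over which $\pi$ is not an
isomorphism is finite and nonempty. Apart from $\CC^n$, every
asymptotically locally Euclidean (ALE) K\"ahler manifold of dimension
at least three, and every asymptotically Euclidean K\"ahler surface, is
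biholomorphic to such an $X$ \cite{HL,HRS}. Write $r$ for the radius
and $\euc$ for the flat form on $Y$. A K\"ahler form $\omega$ on $X$ is
called ALE if, for some $\tau>0$,
\begin{equation}\label{eq:ale}
 |\nabla_{\mathrm{euc}}^j(\omega-\euc)|=O(r^{-\tau-j}),\qquad j\geq0.
\end{equation}

Since $Y$ is $\QQ$-factorial, $E=\pi^{-1}(\Sigma)$ is a union of prime
divisors $E_i$. The relative canonical divisor is $K=\sum a_iE_i$ with
$a_i>-1$. The K\"ahler classes of $X$ are the $\pi$-ample classes
\[
 \alpha=-B,\qquad B=\sum b_iE_i,
\]
and all the real numbers $b_i$ are then positive.

Yao \cite{Yao} proved that a K\"ahler class contains at most one
scalar-flat ALE metric. In this paper we determine which classes
contain one. The answer is an algebraic condition on the germ of
$(X,\alpha)$ along $E$.

\subsection{Existence in the compact case}
The Yau--Tian--Donaldson conjecture relates K\"ahler metrics of constant
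scalar curvature (cscK) on a polarized manifold to K-stability
\cite{Don}. Chen--Cheng \cite{CC1,CC2} showed that coercivity of the
Mabuchi functional implies existence. Building on the variational
method of Berman--Boucksom--Jonsson \cite{BBJ}, Li \cite{Li} deduced
coercivity from an inequality for non-Archimedean potentials.
Boucksom--Jonsson \cite{BJ23} rewrote that inequality in terms of
finite sets of divisorial valuations, extending an invariant of
Dervan--Legendre \cite{DL}. Necessary and sufficient conditions were
then obtained by Boucksom--Jonsson \cite{BJ25} and Darvas--Zhang
\cite{DZ}, and Trusiani \cite{Tru} showed that it is enough to test
uniform stability on ordinary test configurations. Sha \cite{Sha} has
given a variational characterization of positive scalar curvature in a
compact K\"ahler class.

\subsection{Earlier results on ALE manifolds}
Ricci-flat ALE metrics on crepant resolutions were constructed by
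Kronheimer \cite{Kr} and Joyce \cite{Joyce}. Further scalar-flat
examples come from symmetry reductions and from gluing. They include
those of LeBrun \cite{Le88,Le91}, Simanca \cite{Si},
Calderbank--Singer \cite{CS}, Lock--Viaclovsky \cite{LV} and
Apostolov--Rollin \cite{AR}. Han--Viaclovsky \cite{HV} proved a
compactness theorem on minimal surfaces and obtained existence for
several infinite families. These metrics are the local models in the
desingularization theorem of Arezzo--Pacard \cite{AP}, and they occur
as bubbles of cscK surfaces. Their classification was raised as a
problem by Chen--LeBrun--Weber \cite{CLW}. On the compact side,
Boucksom--Jonsson--Trusiani \cite{BJT} showed that coercivity lifts
to resolutions of Fano type, by an argument which needs no ALE model.

\subsection{The difficulties at infinity}
The manifold $X$ has a projective compactification $M$ with K\"ahler
classes $L_k=\alpha+kH$, where $H$ is a divisor at infinity, and
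$(X,\alpha)$ is the limit of $(M,L_k)$ as $k\to\infty$. There are two
obstacles to passing the compact correspondence to this limit.

First, stability of $(M,L_k)$ involves all valuations on $M$, while a
condition intrinsic to $X$ should involve only those with compact
center. Second, the compact correspondence is proved by contradiction.
It gives an inequality $\MM\geq c\Ent-C_k$ with no information about
$C_k$, whereas convergence of the metrics requires a constant
independent of $k$. In dimension two there is the further problem that
the entropy does not control the additive constant of a potential.

\subsection{Main Theorems}
A \emph{test datum} $(v,t)$ consists of a vector $t\in\RR^N$ and
distinct divisorial valuations $v_j=c_j\ord_{F_j}$, $c_j\in\QQ_{>0}$,
$1\leq j\leq N$, whose centers on $X$ lie in $E$. Consider the ideals
\[
 \mathfrak a_p(t)=\{f\in\mathcal O(Y):\ord_{E_i}f\geq pb_i,\
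       v_j(f)\geq p(v_j(B)+t_j)\text{ for all }i,j\}.
\]
With $\mathbf 1=(1,\dots,1)$, set
\[
 e_\alpha(t)=\lim_{p\to\infty}\frac{n!}{p^n}
       \dim\mathcal O(Y)/\mathfrak a_p(t),\qquad
 \VV_\alpha(t)=\int_0^\infty
       \bigl(e_\alpha(t-s\mathbf 1)-e_\alpha(0)\bigr)\,ds.
\]
The function $\VV$ is $C^1$ in $(\alpha,t)$ by Lemma~\ref{lem:local}.
Write $A_X$ for the log discrepancy and $\partial_K$ for the derivative
in $\alpha$ in the direction $K$, and define
\[
 \sA(v,t)=\sum_jA_X(v_j)\frac{\partial\VV_\alpha}{\partial t_j}(t),\qquad
 \sM(v,t)=\sA(v,t)-\partial_K\VV_\alpha(t).
\]
These are local forms of the entropy and the $\beta$-invariant of
\cite{BJ23}. We call $(X,\alpha)$ \emph{uniformly stable} if there is
$\delta_0\in(0,1)$ with $\sM\geq\delta_0\sA$ for all test data.

\begin{mtheorem}\label{thm:main}
For a K\"ahler class $\alpha$ on $X$, the following are equivalent.
\begin{itemize}
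\item[(i)] $\alpha$ contains a scalar-flat ALE K\"ahler metric.
\item[(ii)] $\alpha$ contains an ALE K\"ahler metric of nonnegative
scalar curvature.
\item[(iii)] $(X,\alpha)$ is uniformly stable.
\end{itemize}
The metric in \textup{(i)}, which is unique by \cite{Yao}, satisfies
\eqref{eq:ale} for every $\tau<n$.
\end{mtheorem}

For rational $\alpha$ the condition takes a more familiar form. A
\emph{compactly supported test configuration} consists of a normal
variety $\XX$, a $\CC^*$-equivariant projective morphism
$\XX\to X\times\CC$ which is an isomorphism outside $E\times\{0\}$, and
a $\QQ$-Cartier divisor $\mathcal D$ supported over $E\times\{0\}$, such
that $\LL=\alpha-\mathcal D$ is semiample over $Y\times\CC$. Put
\[
 \sA(\XX,\LL)=(K_{\XX/X\times\CC}+\XX_{0,\mathrm{red}}-\XX_0)\cdot\LL^n,
 \qquad \sM(\XX,\LL)=\sA(\XX,\LL)+K\cdot(\LL^n-\alpha^n).
\]
The second number is the Donaldson--Futaki invariant when $\XX_0$ is
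reduced.

\begin{mcorollary}\label{cor:rational}
If $\alpha$ is rational, the conditions of Theorem~\ref{thm:main} are
equivalent to each of the following.
\begin{itemize}
\item[(iv)] There is $\delta_0>0$ with
$\sM(\XX,\LL)\geq\delta_0\sA(\XX,\LL)$ for every compactly supported test
configuration.
\item[(v)] There are $c,C>0$ such that the relative Mabuchi functional
of \cite{Yao}, taken with the reference form of
Section~\ref{subsec:reference}, satisfies $\MM\geq c\Ent-C$ on bounded
potentials with compact support.
\end{itemize}
\end{mcorollary}

For $y\in\Sigma$, let $X_y$ be the modification of $\CC^n$, or of
$\CC^n/\Gamma$ if $y=0$, at a single point which agrees with $X$ over a
neighborhood of $y$. It carries an induced K\"ahler class $\alpha_y$.

\begin{mcorollary}\label{cor:local}
The class $\alpha$ contains a scalar-flat ALE metric if and only if each
$\alpha_y$ does. In particular, existence does not depend on the
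distances between the points of $\Sigma$.
\end{mcorollary}

When $n=2$, the divisor $E$ has normal crossings and its connected
components are trees of smooth rational curves. For an effective
$\RR$-divisor $D=\sum d_iE_i$, put
\begin{equation}\label{eq:g}
 g(D)=(\alpha-D)\cdot D_{\mathrm{red}}-K\cdot D
     =\sum_{d_i>0}\bigl(\alpha\cdot E_i+(2-\nu_i)d_i\bigr),
\end{equation}
where $\nu_i$ is the number of other components of $D$ which meet
$E_i$. The second equality is the adjunction formula. A path $D(s)$,
$0\leq s\leq1$, of such divisors is \emph{admissible} if its
coefficients are continuous and convex, $D(0)=0$, $D(1)\neq0$, and
$(\alpha-D(s))\cdot E_i\geq0$ for all $i$ and $s$.

\begin{mtheorem}[Surfaces]\label{thm:surfaces}
Let $n=2$. The class $\alpha$ contains a scalar-flat ALE K\"ahler metric
if and only if $\int_0^1g(D(s))\,ds>0$ for every admissible path.
\end{mtheorem}

\begin{mcorollary}\label{cor:all}
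Let $n=2$, and let $N=\sum n_iE_i$ be the negative part of the Zariski
decomposition of $-K$ over $Y$. Every K\"ahler class on $X$ contains a
scalar-flat ALE metric if and only if $n_i\leq1$ for all $i$.
\end{mcorollary}

ALE K\"ahler surfaces which arise from nontrivial deformations of
$\CC^2/\Gamma$ are not treated here. Our argument uses the fact that the
canonical class is supported on $E$.

\subsection{Outline of the proof of existence}
In Section~\ref{sec:fixed} we show that valuations centered outside $E$
change the stability inequality of $(M,L_l)$ by at most $C/l$ times the
energy. The compact theory then gives an analytic inequality in one
fixed class $L_l$, with an error of the same size.

The main step is in Section~\ref{sec:uniform}. Let $\varphi$ be a
potential in $L_k$ with entropy $T$, where $k$ is arbitrarily large. We
show that the part of $\varphi$ below the level $-\eps T$ has energy at
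most $CT/\eps$, with $C$ independent of $k$ and $l$. A rooftop envelope
moves that part into the class $L_l$ and increases the entropy by at
most $\eps T$ plus a constant. A Lelong--Jensen inequality shows that
the energies on the $E_i$ change by at most $C\eps T+CT/(\eps l)$. The
inequality in the single class $L_l$ therefore gives coercivity in all
the classes $L_k$, with uniform constants. In
Section~\ref{sec:existence} we solve twisted cscK equations in $L_k$,
prove Chen--Cheng estimates which do not depend on the volume, and let
$k\to\infty$.

\section{Preliminaries}

We use $\ddc=\frac{\sqrt{-1}}{2\pi}\partial\bar\partial$, so that
$\Ric(\omega)=-\ddc\log\omega^n$ represents $c_1$. We put
$\Delta_\omega=\tr_\omega\ddc$, $S_\omega=\tr_\omega\Ric(\omega)$ and
$\euc=\ddc r^2$. A divisor and its class are denoted by the same
letter, and $[G]$ is the current of integration along $G$. Fix a cutoff
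$\eta_R=\eta(r/R)$ with values in $[0,1]$, equal to one on $\{r\leq R\}$
and supported in $\{r<2R\}$. The mean over a set $U$ is written
$\av_U$.

\subsection{Energies and entropy}
Let $\omega$ be a K\"ahler form on a compact manifold. For a bounded
$\omega$-psh function $\varphi$ and $h(x)=x\log x-x+1$, set
\begin{gather*}
 \Ent(\varphi)=\int h\Bigl(\frac{\omega_\varphi^n}{\omega^n}\Bigr)\omega^n,
 \qquad
 \E(\varphi)=\frac1{n+1}\sum_{j=0}^n\int\varphi\,
       \omega_\varphi^j\wedge\omega^{n-j},\\
 \E_\theta(\varphi)=\sum_{j=0}^{n-1}\int\varphi\,\theta\wedge
       \omega_\varphi^j\wedge\omega^{n-1-j},\qquad
 \JJ_\theta=\E_\theta-\bar\theta\,\E,\qquad
 \bar\theta=\frac{n\int\theta\wedge\omega^{n-1}}{\int\omega^n}.
\end{gather*}
Here $\theta$ is the sum of a smooth closed $(1,1)$-form and the current
of a divisor. For $G$ effective, $\E_{[G]}$ is increasing and concave.
We write $\JJ=\JJ_\omega$. Both $\JJ$ and
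$J(\varphi)=\int\varphi\,\omega^n-\E(\varphi)$ lie between $I/(n+1)$
and $I$, where $I(\varphi)=\int\varphi(\omega^n-\omega_\varphi^n)$.
We will use
\begin{gather}
 \E_{\ddc g}(\varphi)=\int g\,(\omega_\varphi^n-\omega^n),
 \qquad
 -\E(\varphi)\leq\int(-\varphi)\omega_\varphi^n\leq-(n+1)\E(\varphi)
 \quad\text{if }\varphi\leq0,\label{eq:energy}\\
 ax\leq h(x)+e^a-1\qquad(a\in\RR,\ x\geq0).\label{eq:young}
\end{gather}
The formulas for $\Ent$ and $\E_\theta$ also apply to compactly
supported potentials on $X$, and the relative Mabuchi functional of
\cite{Yao} is $\MM=\Ent-\E_{\Ric(\omega)}$.

The next statement collects results of \cite{BB,BDL} on convexity,
\cite{BBEGZ} on compactness, and \cite[Theorem~4.1]{CC2} on existence.

\begin{proposition}\label{prop:compact}
Let $\theta$ be the sum of a smooth closed form and $[G]$, where $G$ is
an effective klt $\RR$-divisor, and suppose that
$\Ric(\omega)+\theta\geq0$.
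\begin{itemize}
\item[(a)] The functional $\Ent+\JJ_\theta$ extends to a lower
semicontinuous and geodesically convex functional on potentials of
finite energy. If it is not bounded below, it is nonpositive along a
geodesic ray $u_s$ with $u_0=0$, $\sup u_s=0$ and $\E(u_s)=-s$.
\item[(b)] If $G=0$ and $\Ent+\JJ_\theta\geq c\JJ-C$ with $c>0$, then
it has a smooth K\"ahler potential $\varphi$ as a minimizer. With
$F=\log(\omega_\varphi^n/\omega^n)$, this potential solves
$\Delta_{\omega_\varphi}F+\tr_{\omega_\varphi}\theta=\bar\theta$.
\end{itemize}
\end{proposition}

The ray in (a) is the usual limit of the geodesic segments from $0$ to
potentials with supremum zero on which the functional tends to
$-\infty$.

\subsection{The compactification and the reference metrics}
\label{subsec:reference}
Resolve the singularities of $\PP^n/\Gamma$ which lie at infinity,
equivariantly for the dilations. This gives a projective orbifold
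$M_0\supset Y$ with an effective very ample divisor $H$ whose support
is $M_0\setminus Y$. Let $M$ be the smooth projective variety obtained
by replacing $Y$ with $X$. On $M$ the divisor $H$ is nef and disjoint
from $E$. There is $k_*$ such that $L_k=\alpha+kH$ is ample for
$k\geq k_*$, and $V_k=L_k^n$ is comparable to $k^n$. Fix a K\"ahler form
$\Omega$ on $M$. Let $\ell_*=-\log|s_H|^2\geq0$ be taken with respect to
a Fubini--Study metric on $H$, with curvature $\omega_H\geq0$.

Replacing $H$ by a multiple and gluing $\ell_*$ to $r^2$ by a regularized
maximum on an annulus, we obtain a function $\ell$ on $Y$ with the
following properties. It equals $r^2$ for $r\leq5$, it is at least one
for $r\geq1$, the difference $\ell-\ell_*$ is constant near $H$, and
$\ddc\ell$ extends to an orbifold K\"ahler form on $M_0$.

Since $H^1(X,\mathcal O_X)=0$, every K\"ahler form in $\alpha$ can be
written as $\ddc\Phi-[B]$. By the same gluing we may change $\Phi$,
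outside any given compact set, into $k\ell+\text{const}$ for any large
$k$. The form then extends to a K\"ahler form in $L_k$. We may instead
change $\Phi$ into $C\log r^2+\text{const}$, which gives a semipositive
form. These remarks apply to every $\pi$-ample class.

Gluing first to $C\log(1+r^2)$ and then to $r^2$, and adding a
logarithm cut off at a large radius, we get for any $c_*\in\RR$ a
K\"ahler form
\[
 \omega=\ddc\Psi-[B],\qquad \Psi=r^2+c_*\log r^2\quad\text{for }r\geq R_0,
\]
where $\Sigma\subset\{r<R_0\}$. If $n\geq3$ we take $c_*=0$. If $n=2$,
then $\omega$ is scalar-flat for $r\geq R_0$, and
$\omega^2=(1+c_*r^{-2})\euc^2$ there. By Stokes' theorem
$\int_XS_\omega\omega^2$ is a nonconstant affine function of $c_*$, and
we choose $c_*$ so that it vanishes. This $\omega$ is our reference
form. The function $F_\omega=\log(\omega^n/\euc^n)$ satisfies
$\ddc F_\omega+[K]=-\Ric(\omega)$.

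For large $k$ put $\Psi_k(z)=k\ell(z/\sqrt k)+\gamma_k(z)$, where
$\gamma_k=\Psi-r^2$ for $r\leq2\sqrt k$, and
$\gamma_k=c_*\bigl(\log k+\eta_{2\sqrt k}\log(r^2/k)\bigr)$ for
$r\geq R_0$. On $M$ define
\[
 \omega_k=\ddc\Psi_k-[B]+k[H],\qquad
 \theta_k=\ddc(\eta_{\sqrt k}F_\omega)+[K],\qquad \hr=\min\{r,\sqrt k\}.
\]
Then $\omega_k$ is a K\"ahler form in $L_k$ which equals $\omega$ for
$r\leq2\sqrt k$. The form $\theta_k$ is smooth, represents $K$, and
equals $-\Ric(\omega)$ for $r\leq\sqrt k$. By scaling, there is $A$
independent of $k$ with
\begin{equation}\label{eq:twist}
 \Ric(\omega_k)+\theta_k+\frac Ak\,\omega_k\geq0.
\end{equation}
We have $\bar\theta_k=b/V_k$, where $b=nK\cdot\alpha^{n-1}$.

\begin{lemma}\label{lem:geometry}
The following hold on $(M,\omega_k)$, with constants independent of $k$.
\begin{itemize}
\item[(a)] The ball of radius $c(1+\hr(x))$ about any point $x$ has
holomorphic coordinates in which, after scaling to unit size,
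$\omega_k$ is uniformly equivalent to the flat metric and has bounded
derivatives of all orders.
\item[(b)] Balls of radius $\varrho\leq\operatorname{diam}M$ have volume
comparable to $\varrho^{2n}$. For some $a>0$, the Green function
satisfies $|\mathcal G(x,y)|\leq Cd(x,y)^{2-2n}$ and
\[
 |\mathcal G(x,y)-\mathcal G(x',y)|\leq Cd(x,x')^ad(x,y)^{2-2n-a}
 \quad\text{if }2d(x,x')\leq d(x,y).
\]
\item[(c)] $\omega_k^n\leq(2+\hr)^C\Omega^n$,
$\ \ell(z)-\ell(z/\sqrt k)\leq C\log(2+\hr)$, and
$\ \ell(z/\sqrt k)\geq\hr^2/k$.
\end{itemize}
\end{lemma}

\begin{proof}
Outside $\{r\leq R_0\}$, a dilation identifies $\omega_k$ with
$k\,\ddc\ell$ up to the term $\ddc\gamma_k$, and the two metrics are
uniformly equivalent. This gives (a) and the volume bounds. The
Poincar\'e inequality on balls holds on the fixed orbifold $M_0$, is
scale invariant, and survives a fixed modification of a compact set
\cite{CSC}. Volume doubling and the Poincar\'e inequality imply Gaussian
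and H\"older bounds for the heat kernel \cite{SC}. Integrating these in
time, with the spectral gap $c/k$, we get (b).

The dilations are generated by a holomorphic vector field on $M_0$
which is tangent to $H$. Hence $|r\partial_r\ell|\leq C\min\{r^2,1\}$, and
the flow for time $\log\varrho$ has derivative at most $\varrho^C$.
This gives the first two bounds in (c). The third follows from the
choice of $\ell$.
\end{proof}

\subsection{Non-Archimedean potentials}
Let $L$ be an ample real class on $M$. We use the pluripotential theory
of \cite{BJ22} on the Berkovich space of $M$ over the trivially valued
field $\CC$. An $L$-psh function attains its supremum at the trivial
valuation $v_0$. We give $\MA(\varphi)$ the total mass $L^n$. In terms of
the energy pairing,
\[
 \E(\varphi)=\frac{(L,\varphi)^{n+1}}{n+1},\qquad
 \E_\theta(\varphi)=(\theta,0)\cdot(L,\varphi)^n,\qquad
 \Ent(\varphi)=\int A_M\,\MA(\varphi).
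\]
The functionals $\JJ_\theta$ and $\JJ$ are defined as before and satisfy
the same inequalities. For $\theta$ nef, $\E_\theta$ is increasing. A
measure is divisorial if it is carried by finitely many divisorial
valuations, among which we count $v_0$. We use the following results.

\begin{itemize}
\item[(N1)] \cite{BJ22,BJ23} Every divisorial measure of mass $L^n$ is
$\MA(\varphi)$ for a unique continuous $L$-psh function with
$\sup\varphi=0$. Every potential of finite energy with supremum zero is
a strong limit of such functions with converging entropies. The
energies above are strongly continuous.
\item[(N2)] \cite[Section~2]{BJ23} For distinct nontrivial divisorial
valuations $v_j=c_j\ord_{F_j}$, let $P(t)$ be the largest $L$-psh
function with $P(t)\leq0$ and $P(t)(v_j)\leq-t_j$. On a smooth model
containing the $F_j$, let $D_s$ be the divisor with coefficient
$\max\{(t_j-s)_+/c_j:F_j=F\}$ along each $F$. Then
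\[
 -\E(P(t))=\int_0^\infty\bigl(L^n-\vol(L-D_s)\bigr)\,ds.
\]
The measure $\MA(P(t))$ is carried by $v_0$ and the $v_j$, and its mass
at $v_j$ is $-\partial_{t_j}\E(P(t))$. Conversely, the functions
$\varphi$ in (N1) equal $P(t)$ with $t_j=-\varphi(v_j)$.
\item[(N3)] \cite{BBJ,Li}, \cite[Theorem~C]{BJ25} Let $L$ be rational,
and fix a K\"ahler form in $L$. Each $\varphi$ of finite energy defines
a maximal geodesic ray $u_s$ with $u_0=0$. It dominates every
subgeodesic ray from $0$ whose non-Archimedean limit is at most
$\varphi$, and $\sup u_s=s\sup\varphi$. The slopes at infinity of $\E$,
of $\E_\theta$ for smooth $\theta$, and of $\Ent$ along $u_s$ are
$\E(\varphi)$, $\E_\theta(\varphi)$ and $\Ent(\varphi)$. Every geodesic
ray with $\Ent(u_s)=O(s)$ is maximal.
\item[(N4)] \cite[Theorem~C and Section~5]{BJsyn} Fix a functional
$\mathcal F$ on probability measures of finite energy and a smooth
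closed form, or a class, $\theta$. The supremum of the numbers $\sigma$
for which $L^n\mathcal F(\MA/L^n)+\JJ_\theta-\sigma\JJ$ is bounded below
is continuous in $L$. This holds in both the complex and the
non-Archimedean settings.
\end{itemize}

\begin{lemma}\label{lem:local}
The function $\VV$ is $C^1$ in $(\alpha,t)$, and its derivatives extend
continuously to real values of the $c_j$ for which the $v_j$ remain
distinct. For $k$ large, locally uniformly in $(\alpha,t)$, the function
$P(t)$ in the class $L_k$ satisfies $\sup P(t)=0$ and
\[
 \Ent(P(t))=\sA(v,t),\qquad \E_\theta(P(t))=-\partial_\theta\VV_\alpha(t)
\]
for every class $\theta$ supported on $E$.
\end{lemma}

\begin{proof}
The ideals $\mathfrak a_p(t-s\mathbf 1)$ contain the $Cp$-th power of the
ideal of $\Sigma$. For large $k$, the sections of $pkH$ generate jets of
this order along $\Sigma$, and $L_k-D_0$ is big. Hence $\sup P(t)=0$ and
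\[
 e_\alpha(t-s\mathbf 1)-e_\alpha(0)=L_k^n-\vol(L_k-D_s).
\]
By (N2), $\VV_\alpha(t)=-\E(P(t))$. The volume is $C^1$ on the big cone
\cite{BFJ}. The divisor $D_s$ is locally Lipschitz in $(t,c)$, and
smooth near a given $(t,c)$ for all but finitely many $s$. The
regularity statements follow by dominated convergence, and the formula
for the entropy follows from (N2).

Write $f(L,t)=\E(P(t))$ for an arbitrary ample class $L$. If $\theta$ is
nef, then $P(t)$ is a candidate for the envelope in $L+\eps\theta$, so
$\partial_\theta f\geq\E_\theta(P(t))$. Since $f$ is homogeneous of degree
$n+1$ in $(L,t)$,
\[
 \partial_Lf=(n+1)\E(P(t))-\int P(t)\,\MA(P(t))=\E_L(P(t)).
\]
The linear function $\theta\mapsto\partial_\theta f-\E_\theta(P(t))$ is
thus nonnegative on the nef cone and zero at an interior point. It
therefore vanishes identically.
\end{proof}

\section{Nonnegative scalar curvature and stability}\label{sec:necessity}

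In this section we prove that (ii) implies (iii) in
Theorem~\ref{thm:main}. We represent a test datum by a geodesic ray with
compact support, using a barrier as in \cite[Section~3]{Yao}. To obtain a
uniform inequality, we start the ray at a metric whose cone at infinity
has positive scalar curvature.

\begin{lemma}\label{lem:ray}
Let $\alpha$ be rational, let $\omega'\in\alpha$ be a K\"ahler form with
$\omega'\geq cr^{-1}\euc$ at infinity, and let $(v,t)$ be a test datum.
There are a radius $R$, a K\"ahler form on $M$ equal to $\omega'$ on
$\{r\leq2R\}$, and a geodesic ray of bounded potentials $u_s\leq0$
supported in $\{r<2R\}$, with $u_0=0$, such that
\[
 \lim_{s\to\infty}\frac{\Ent(u_s)}s=\sA(v,t),\qquad
 \lim_{s\to\infty}\frac{\E_\theta(u_s)}s=-\partial_\theta\VV_\alpha(t)
\]
for every smooth closed $(1,1)$-form $\theta$ on $X$.
\end{lemma}

\begin{proof}
Put $g=\eta_R\sum_y\log(|z-y|^2/9R^2)$, where $y$ runs over the preimage
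of $\Sigma$ in $\CC^n$. For large $R$ we have $g\leq0$. The function $g$
is psh on $\{r<R\}$, with logarithmic poles along $E$, and
$\ddc g\geq-CR^{-2}\euc$ elsewhere. Let $t_*=\max_j|t_j|$. For $N$ large,
independently of $R$, the non-Archimedean limit of
$w_s=\max\{Ng,-st_*\}$ equals $-t_*$ at every $v_j$. Choose $R$ so large
that $Ng$ is $\omega'$-psh. Then choose an integer $k$ so large that
Lemma~\ref{lem:local} applies and $\omega'|_{\{r\leq2R\}}$ extends to a
K\"ahler form in $L_k$.

The maximal ray of $P(t)$ satisfies $w_s\leq u_s\leq0$ by (N3). By
cutting off a potential, we may change $\theta$ outside $\{r\leq2R\}$
into a compactly supported form whose class on $M$ is supported on $E$.
The limits now follow from (N3) and Lemma~\ref{lem:local}.
\end{proof}

\begin{lemma}\label{lem:cone}
Suppose that $\alpha$ contains an ALE form $\omega_0$ with
$S_{\omega_0}\geq0$. For small $\eps>0$ it contains a K\"ahler form
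$\omega_\eps$ which is comparable to $r^{-2\eps}\euc$ at infinity and
satisfies $S_{\omega_\eps}\geq c_\eps(1+r)^{2\eps-2}$ with $c_\eps>0$.
\end{lemma}

\begin{proof}
We may assume $\tau<1$ in \eqref{eq:ale}. The cone metric
$\ddc r^{2-2\eps}$ has scalar curvature
$n(n-1)\eps(1-\eps)^{-1}r^{2\eps-2}$. Put
$w_\eps=(1-\eta_{R_0})(r^{2-2\eps}-r^2)$ and
$\dot w=\partial_\eps w_\eps|_{\eps=0}$. The linearization $DS$ of the
scalar curvature at $\omega_0$ therefore satisfies
\[
 DS(\dot w)=n(n-1)r^{-2}+O(r^{-2-\tau}\log r).
\]
Choose $q\in C_c^\infty(X)$ with $DS(\dot w)+q\geq(1+r)^{-2}$.

We have $DS(\zeta)=-\mathscr L\zeta+
\operatorname{Re}\langle\partial S_{\omega_0},\partial\zeta\rangle$, where
$\mathscr L$ is the real Lichnerowicz operator. By
\cite[Proposition~A.1]{Yao}, on any ALE K\"ahler manifold this operator
is surjective between the weighted H\"older spaces of growth rates
$\lambda$ and $\lambda-4$, for every nonintegral $\lambda>4-2n$. So there
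is a smooth solution of $-\mathscr L\zeta=q$ with
$|\nabla^j\zeta|=O(r^{1/2-j})$ for $j\leq4$. Set
$\omega_\eps=\omega_0+\ddc(w_\eps+\eps\zeta)$.

On $\{r\leq\eps^{-4/\tau}\}$ this is a small perturbation of $\omega_0$,
and
\[
 S_{\omega_\eps}\geq S_{\omega_0}
 +\eps\operatorname{Re}\langle\partial S_{\omega_0},\partial\zeta\rangle
 +(\eps-C\eps^2\log^2\eps)(1+r)^{-2}.
\]
Up to $O(\eps^2(1+r)^{-2})$, the sum of the first two terms is the value
of $S_{\omega_0}$ at a nearby point, which is nonnegative. Thus
$S_{\omega_\eps}\geq\frac\eps2(1+r)^{-2}$ in this region. On its
complement, $\omega_\eps$ differs from the cone metric by a relative
error $O(r^{2\eps-\tau})=O(\eps^2)$, with two scaled derivatives. Hence
$S_{\omega_\eps}\geq c\eps r^{2\eps-2}$ there.
\end{proof}

\begin{proof}[Proof that \textup{(ii)} implies \textup{(iii)}]
Choose $C_0$ so that $K+C_0\alpha$ is $\pi$-ample, and a semipositive
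form $\chi$ in this class equal to $C\ddc\log r^2$ at infinity. By
Lemma~\ref{lem:cone} there are $\omega'\in\alpha$ and $\delta>0$ with
$S_{\omega'}>\delta\tr_{\omega'}\chi$ on $X$. This inequality persists if
a small compactly supported closed $(1,1)$-form is added to $\omega'$. It
therefore holds, with the same $\chi$ and $\delta$, for a form $\omega'$
in any rational class $\alpha'$ near $\alpha$.

Let $u_s$ be the ray of Lemma~\ref{lem:ray} for $\alpha'$, and put
\[
 f(s)=\Ent(u_s)-\E_{\Ric(\omega')}(u_s)+\delta\E_\chi(u_s).
\]
The restriction of $\chi$ to $\{r\leq2R\}$ extends to a semipositive form
on $M$, and $\E(u_s)$ is linear. So $f$ is convex by
Proposition~\ref{prop:compact}. Since $\Ent\geq0$ and $u_s\leq0$,
integration by parts gives
\[
 f(s)\geq-\int u_s(S_{\omega'}-\delta\tr_{\omega'}\chi)\,\omega'^n-CI(u_s)
       \geq-CI(u_s).
\]
We have $\E(u_s)=s\int\dot u_0\,\omega'^n$. Indeed, this holds for
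$C^{1,1}$ geodesics, and follows in general by monotone convergence on
approximating $u_1$ from above by smooth potentials. Therefore
\[
 I(u_s)\leq(n+1)\int(u_s-s\dot u_0)\,\omega'^n=o(s)\qquad(s\downarrow0).
\]
By convexity $f\geq0$. Its slope at infinity is
$\sA-(1+\delta)\partial_K\VV-\delta C_0\partial_\alpha\VV$, evaluated at
$\alpha'$. Since $u_s\leq0$ and $\alpha$ is K\"ahler,
$\partial_\alpha\VV\geq0$. Hence $(1+\delta)\sM\geq\delta\sA$ for
$\alpha'$. By Lemma~\ref{lem:local} we may let $\alpha'\to\alpha$.
\end{proof}

\section{An inequality in a fixed compact K\"ahler class}\label{sec:fixed}

In Sections~\ref{sec:fixed} and~\ref{sec:uniform} we assume that
$(X,\alpha)$ is uniformly stable with constant $\delta_0$. We first
estimate the effect of the valuations which are not centered in $E$.

\begin{lemma}\label{lem:na}
There is $C$ such that, for all large $l$,
\[
 (1-\delta_0)\Ent+\JJ_K\geq-\frac Cl\,\JJ
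\]
on non-Archimedean potentials of finite energy in the class $L_l$.
\end{lemma}

\begin{proof}
By (N1) we may assume that $\sup\varphi=0$ and that $\MA(\varphi)$ is
divisorial. Put $I=\int(-\varphi)\MA(\varphi)$, so that
$-\E(\varphi)\leq I\leq(n+1)\JJ(\varphi)$. As $\bar K=O(l^{-n})$, it
suffices to prove
\begin{equation}\label{eq:na}
 (1-\delta_0)\Ent(\varphi)+\E_K(\varphi)\geq-CI/l.
\end{equation}
Let $U=\{v:v(E)>0\}$ be the open set of points centered in $E$, and let
$\nu$ be the restriction of $\MA(\varphi)$ to $U$. Put $\varphi_0=\varphi$.
For $m\geq1$, let $\varphi_m$ be the potential in $L_{2^ml}$ with supremum
zero whose measure is $\nu$ plus a multiple of $\delta_{v_0}$. We
compare $\varphi_m$ and $\varphi_{m+1}$ in the class $L_{2k}=L_k+kH$, where
$k=2^ml$.

Since $H$ is nef and trivial near $E$, the mixed measures of $\varphi_m$
which contain a factor $H$ are nonnegative and vanish on $U$. This is
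the projection formula for piecewise linear potentials, and it passes
to uniform limits because $U$ is open. Thus the measure of $\varphi_m$
in the class $L_{2k}$ still restricts to $\nu$ on $U$. For the same
reason, $\E_{E_i}(\varphi_m)$ has the same value in the two classes.

Let $\psi=\max\{\varphi_m,\varphi_{m+1}\}$. The open set
$\{\varphi_m>\varphi_{m+1}\}$ does not contain $v_0$, and on it
$\MA(\psi)=\MA(\varphi_m)\geq\MA(\varphi_{m+1})$. Hence
\[
 \int(\psi-\varphi_{m+1})\bigl(\MA(\varphi_{m+1})-\MA(\psi)\bigr)\leq0.
\]
This forces $\psi-\varphi_{m+1}$ to be constant \cite{BJ22}, and so
$\varphi_m\leq\varphi_{m+1}$. In particular, for $m\geq1$,
\begin{equation}\label{eq:Im}
 \int(-\varphi_m)\MA_{L_k}(\varphi_m)=\int(-\varphi_m)\,d\nu\leq I.
\end{equation}

Write $d(\theta)=\E_\theta(\varphi_{m+1})-\E_\theta(\varphi_m)$, computed
in $L_{2k}$. It is linear in $\theta$ and nonnegative on nef classes. We
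claim that also $d(E_i)\geq0$. For a piecewise linear psh function
$\psi$, decompose the pullback of $E_i\times\PP^1$ to a test
configuration into its strict transform and its vertical part. This
gives
\[
 \E_{E_i}(\psi)-\int v(E_i)\,\MA(\psi)=(L_{2k}|_{E_i},\psi|_{E_i})^n,
\]
and the right side is increasing in $\psi$. The functions
$\max\{-v(E_i),-N\}$ are $C'L_{2k}$-psh with $C'$ independent of $N$.
Integration by parts therefore shows that $\int v(E_i)\MA(\psi)$ is
Lipschitz in $\psi$ for the supremum norm. So the left side is
increasing on all continuous psh functions. The integrals for
$\varphi_m$ and $\varphi_{m+1}$ both equal $\int v(E_i)\,d\nu$, and the
claim follows.

Since $L_{k_*}=k_*H-B$ is ample and $\E_H(\varphi_{m+1})\leq0$,
\[
 \sum b_i\,d(E_i)\leq k_*d(H)\leq-k_*(H,0)\cdot(L_k+kH,\varphi_m)^n
       \leq\frac{CI}k.
\]
In the last step we expanded the pairing and used the ampleness of
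$2L_k-kH$, together with \eqref{eq:Im}. Hence $|d(K)|\leq CI/k$. Summing
over $m$, we obtain
\[
 |\E_K(\varphi_m)-\E_K(\varphi)|\leq CI/l\qquad\text{for all }m.
\]

Let $v_j$ be the atoms of $\nu$. For $m\geq1$ we have
$\varphi_m=P(t^{(m)})$ by (N2), where $0\leq t_j^{(m)}\leq-\varphi(v_j)$.
These vectors are bounded, so Lemma~\ref{lem:local} applies for large
$m$. Uniform stability gives
$(1-\delta_0)\int A_X\,d\nu+\E_K(\varphi_m)\geq0$, and \eqref{eq:na}
follows.
\end{proof}

\begin{proposition}\label{prop:fixed}
There are $\delta,C>0$ such that, for every large $l$ and every bounded
$\omega_l$-psh function $\psi\leq0$,
\[
 \Ent(\psi)+\E_{\theta_l}(\psi)+\delta\E_{[B]}(\psi)
       \geq\frac Cl\,\E(\psi)-C_l,
\]
where $C_l$ does not depend on $\psi$.
\end{proposition}

\begin{proof}
Write $[B]=\theta_B+\ddc g_B$ with $\theta_B$ smooth. Choose $C_1$ so that
$e^{-g_B/C_1}$ is integrable, and put $\delta=\delta_0/C_1$. Then
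$\delta B$ is klt. By \eqref{eq:energy} and \eqref{eq:young}, for any
fixed K\"ahler form on $M$,
\begin{equation}\label{eq:B}
 \delta\JJ_{[B]}\geq\delta\JJ_{\theta_B}-\delta_0\Ent-\text{const}.
\end{equation}

Let $L'$ be a rational class close to $L_l$, with a K\"ahler form
$\omega'$ close to $\omega_l$. By (N4) and homogeneity, the inequality of
Lemma~\ref{lem:na} holds in $L'$, with $2C$ in place of $C$. We also have
$\JJ_B\geq-C\JJ/l$ for non-Archimedean potentials in $L'$. Indeed, if
$\sup\varphi=0$, then ampleness of $k_*H-B$ and of $L'-lH/2$ gives
\[
 \E_B(\varphi)\geq k_*\E_H(\varphi)\geq\frac{2k_*}l\E_{L'}(\varphi)
       \geq-\frac Cl\JJ(\varphi).
\]
Thus there is $C_2\geq2A$, independent of $l$, such that
\begin{equation}\label{eq:strict}
 (1-\delta_0)\Ent(\varphi)+\JJ_K(\varphi)+\delta\JJ_B(\varphi)
       +\frac{C_2}l\JJ(\varphi)>0
\end{equation}
for all nonconstant $\varphi$ in the class $L'$.

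Consider $\Ent+\JJ_{\theta_l}+\delta\JJ_{[B]}+C_2l^{-1}\JJ$ on
$\omega'$-psh functions. Proposition~\ref{prop:compact} applies to it by
\eqref{eq:twist}. Suppose that it is not bounded below, and let $u_s$ be
the resulting ray. By \eqref{eq:B}, the functional
\[
 (1-\delta_0)\Ent+\JJ_{\theta_l}+\delta\JJ_{\theta_B}+C_2l^{-1}\JJ
\]
is bounded above along $u_s$. Hence $\Ent(u_s)=O(s)$, and the ray is
maximal. Its limit $\varphi$ has $\sup\varphi=0$ and $\E(\varphi)=-1$.
Taking slopes contradicts \eqref{eq:strict}.

We now let $L'\to L_l$ and apply (N4) in the complex setting, with
$\mathcal F$ the entropy relative to $e^{-\delta g_B}\Omega^n$ and
$\theta=\theta_l+\delta\theta_B$. We find that
$\Ent+\JJ_{\theta_l}+\delta\JJ_{[B]}+2C_2l^{-1}\JJ$ is bounded below in
the class $L_l$. For $\psi\leq0$ we have $\JJ(\psi)\leq-n\E(\psi)$ by
\eqref{eq:energy}. Since $\bar K$ and $\bar B$ are $O(l^{-n})$, the
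proposition follows.
\end{proof}

\section{Uniform coercivity}\label{sec:uniform}

For a smooth K\"ahler potential $\varphi$ on $(M,\omega_k)$, set
\[
 \MM_k(\varphi)=\Ent(\varphi)+\E_{\theta_k}(\varphi)-b\av_M\varphi.
\]
This functional is unchanged when a constant is added to $\varphi$.

\begin{theorem}\label{thm:coercive}
There are $c,C>0$ such that $\MM_k\geq c\Ent-C$ for all large $k$.
\end{theorem}

\subsection{Framework of the proof}
Put $G_0=\eta_{R_0}F_\omega$, $G_1=(\eta_{\sqrt k}-\eta_{R_0})F_\omega$ and
$\mu_k=e^{-G_0}\omega_k^n$. Near $E$ the measure $\mu_k$ is the Euclidean
volume form. Define
\begin{gather*}
 \Ent_\mu(\varphi)=\int h(\omega_\varphi^n/\mu_k)\,\mu_k,\qquad
 \NN=\Ent_\mu+\E_{[K]},\\
 \mathcal R(\varphi)=\int G_1(\omega_\varphi^n-\omega_k^n)-b\av_M\varphi.
\end{gather*}
Up to a constant independent of $k$, we have
$\Ent_\mu(\varphi)=\Ent(\varphi)+\int G_0\,\omega_\varphi^n$. As $Y$ is klt,
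$e^{a|G_0|}$ is locally $\mu_k$-integrable for small $a>0$. Hence
\eqref{eq:energy} and \eqref{eq:young} give
\begin{equation}\label{eq:split}
 \MM_k=\NN+\mathcal R+\text{const},\qquad \Ent\leq C(1+\Ent_\mu),
\end{equation}
uniformly in $k$. The advantage of $\NN$ is that its energy term is
Lipschitz for the supremum norm on $E$.

Fix $\varphi$ and put
\[
 T=T_0+\Ent(\varphi),\qquad \varrho_0=\min\{T^{1/2n},\sqrt k\},
\]
where $T_0$ is a large constant. We normalize $\varphi$ to have mean zero
on $\{r<\varrho_0\}$. The first lemma describes $\varphi$ away from $E$.

\begin{lemma}\label{lem:far}
For $T_0$ and $k$ large, the following hold with constants independent
of $k$, $T_0$ and $\varphi$.
\begin{itemize}
\item[(a)] $\varphi\leq T^{3/4}$ on $\{r\leq\varrho_0\}$.
\item[(b)] The set $W=\{\varphi<-T^{3/4}-\hr^2/4\}$ satisfies
$\int_W\log(2+\hr)\,\omega_\varphi^n\leq\eps T+C_\eps$ for every $\eps>0$.
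\item[(c)] $|\mathcal R(\varphi)|\leq\eps T+C_\eps$ for every $\eps>0$.
\end{itemize}
\end{lemma}

The second replaces $\varphi$ by a potential in a fixed class.

\begin{lemma}\label{lem:replace}
Let $\eps>0$ be small and $l=\eps^{-2}$. If $T_0$ and $k$ are large in
terms of $\eps$, there is a bounded $\omega_l$-psh function $\psi\leq0$
with
\[
 -\E(\psi)\leq\frac{CT}\eps,\qquad
 |\E_{[E_i]}(\psi)-\E_{[E_i]}(\varphi)|\leq C\eps T,\qquad
 \Ent_\mu(\psi)\leq\Ent_\mu(\varphi)+\eps T+C_\eps.
\]
The functionals of $\psi$ are taken on $(M,\omega_l)$. The constants are
independent of $k$ and $\varphi$, and $C$ is also independent of $\eps$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:coercive}]
On $(M,\omega_l)$, the functionals $\NN$ and $\Ent+\E_{\theta_l}$ differ by
a bounded amount. Applying Proposition~\ref{prop:fixed} to the function
$\psi$ of Lemma~\ref{lem:replace}, we obtain
\[
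 \NN(\varphi)+\delta\E_{[B]}(\varphi)\geq-C\eps T-C_\eps.
\]
Since $\psi\leq0$, the same lemma gives $\E_{[E_i]}(\varphi)\leq C\eps T$.
All $b_i$ are positive, so
$-\E_{[K]}(\varphi)\leq-C_3\E_{[B]}(\varphi)+C\eps T$ with
$C_3=\max|a_i|/b_i$. Therefore
\[
 \Ent_\mu(\varphi)=\NN(\varphi)-\E_{[K]}(\varphi)
       \leq(1+C_3/\delta)\NN(\varphi)+C\eps T+C_\eps.
\]
By \eqref{eq:split} and Lemma~\ref{lem:far}(c), we get
$\MM_k(\varphi)\geq c\Ent(\varphi)-C\eps T-C_\eps$, where $c>0$ and $C$ do
not depend on $\eps$. Choose $\eps$ with $C\eps\leq c/2$, and then choose
$T_0$.
\end{proof}

\subsection{The potential away from the exceptional set}
Write $\Delta=\Delta_{\omega_k}$, $f=\omega_\varphi^n/\omega_k^n$ and
$g=n(f^{1/n}-1)$. Then $g^2\leq Ch(f)$ and $0\leq f-1-g\leq Ch(f)$. By the
arithmetic--geometric mean inequality, $\sigma=\Delta\varphi-g$ is
nonnegative. Since $\Delta\varphi$ and $f-1$ have integral zero,
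$\int\sigma\,\omega_k^n=\int(f-1-g)\,\omega_k^n$. This cancellation between
trace and determinant is borrowed from \cite[Section~2.3]{Yao}. It
gives
\begin{equation}\label{eq:laplace}
 \Delta\varphi=g+\sigma,\qquad
 \|g\|_{L^2}^2+\|\sigma\|_{L^1}+\|f-1-\Delta\varphi\|_{L^1}\leq CT.
\end{equation}

Let $U$ be a ball of radius $\varrho$ and center $x_0$. By
Lemma~\ref{lem:geometry}(b), the mean of
$|\mathcal G(x,y)-\mathcal G(x',y)|$ over $x,x'\in U$ is at most
$C\varrho^{2-2n}(1+d(x_0,y)/\varrho)^{2-2n-a}$. As a function of $y$, this
has $L^2$ norm at most $C\varrho^{2-n}$. Green's formula and
\eqref{eq:laplace} give
\begin{equation}\label{eq:osc}
 \av_U|\varphi-\av_U\varphi|\leq C\bigl(T^{1/2}\varrho^{2-n}
       +T\varrho^{2-2n}\bigr).
\end{equation}

\begin{proof}[Proof of Lemma~\ref{lem:far}]
For $\varrho\geq\varrho_0$, the left side of \eqref{eq:osc} is at most
$CT^{1/2}\varrho^{2-n}$. This is clear if $\varrho_0=T^{1/2n}$. If
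$\varrho_0=\sqrt k$, it follows from $\av_M|\varphi-\av_M\varphi|\leq Ck$,
which is a consequence of $\Delta\varphi\geq-n$. Summing over dyadic
radii, we find that
\begin{equation}\label{eq:mean}
 \av_{B(x,\varrho_0)}|\varphi|\leq CT^{1/2}\log(T+\hr(x))
 \quad\text{for all }x\in M,
\end{equation}
and that $|\av_M\varphi|\leq CT^{1/2}$ when $n\geq3$.

We use the following standard consequence of the compactness of psh
functions and Skoda's integrability theorem. If $u$ is psh on a ball,
and the mean of $|u|$ over a fixed proportional subregion is at most
$\Lambda$, then $u\leq C\Lambda$ on the ball of half the radius, and the
mean of $e^{-cu/\Lambda}$ there is at most $C$. We apply this to
$\Psi+\varphi$, viewed as a psh function on
$\{|z|<2\varrho_0\}\subset\CC^n$. We also apply it on the coordinate balls
of radius $c\varrho_0$ about the points with $\hr\geq\varrho_0$, where
$\omega_k$ has a potential bounded by $C\varrho_0^2\leq CT^{1/2}$. In each
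case $\Lambda$ is given by \eqref{eq:mean}.

This proves $\varphi\leq CT^{1/2}\log T$ on $\{R_0\leq r\leq\varrho_0\}$.
Since $\Delta\varphi\geq-n$, the bound extends to $\{r\leq R_0\}$, and (a)
follows. Next,
\[
 \frac{T^{3/4}+\hr^2/4}{T^{1/2}\log(T+\hr)}\geq c\,\hr^{1/2}.
\]
So, outside $\{r\leq R_0\}$, the set $W$ fills a fraction at most
$C\exp(-c\sup\hr^{1/2})$ of each of these balls. Summing over a covering
with bounded overlap, we get $\int_W(2+\hr)^N\omega_k^n\leq C_N$ for every
$N$. Now (b) follows from \eqref{eq:young} with $a=\eps^{-1}\log(2+\hr)$.

If $n\geq3$, then $G_1=0$ and (c) is already proved. Let $n=2$, and split
$G_1=G'+G''$ with $G''=(\eta_{\sqrt k}-\eta_{\varrho_0})F_\omega$. Since
$F_\omega=O(r^{-2})$, \eqref{eq:young} gives
\[
 \Bigl|\int G'(f-1)\,\omega_k^2\Bigr|\leq\eps T+C_\eps\int G'^2\omega_k^2
       \leq\eps T+C_\eps\log T.
\]
If $\varrho_0=\sqrt k$, then $G''=0$ and $|\av_M\varphi|\leq CT^{1/2}$, and
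we are done. Otherwise $|G''|\leq CT^{-1/2}$, so by \eqref{eq:laplace},
\[
 \int G''(f-1)\,\omega_k^2=\int\varphi\,\Delta G''\,\omega_k^2+O(T^{1/2}).
\]
The function $F_\omega$ is harmonic for $r\geq R_0$. Hence
$\Delta G''=\zeta_{\sqrt k}-\zeta_{\varrho_0}$, where $\zeta_\varrho$ is the
restriction of $\Delta(\eta_\varrho F_\omega)$ to
$\{\varrho<r<2\varrho\}$, and $|\zeta_\varrho|\leq C\varrho^{-4}$. The form
$\ddc(\eta_\varrho F_\omega)+[K]$ represents $K$ and has trace
$\zeta_\varrho-S_\omega$. By our choice of $c_*$, it follows that
$\int\zeta_\varrho\,\omega^2=b$. The oscillation bound at the radii
$\sqrt k$ and $\varrho_0$ now gives
$\int\varphi\,\Delta G''\omega_k^2=b\av_M\varphi+O(T^{1/2})$, which
proves (c).
\end{proof}

\subsection{The rooftop envelope in a fixed class}
\begin{proof}[Proof of Lemma~\ref{lem:replace}]
Constants $C$ in this proof do not depend on $\eps$ or $l$. We enlarge
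$T_0$ and $k$ in terms of $\eps$ whenever necessary.

\subsubsection*{The energy of the sublevel sets}
We use an auxiliary Monge--Amp\`ere equation, in the spirit of
Guo--Phong--Tong \cite{GPT}. By Lemma~\ref{lem:far}(b),
$\int_W\omega_\varphi^n\leq CT$. Also $W$ misses the nonempty open set
$\{\varphi>-1\}$. So for a large constant $C_4$, the number
$\kappa=\min\{k,C_4T^{1/n}\}$ satisfies $\int_W\omega_\varphi^n<V_\kappa$.
We may assume $\kappa>l$. Put
\[
 \widehat\omega=\omega_l+(\kappa-l)\omega_H,\qquad
 q=\Psi_l-\Psi_k,\qquad p=q+(\kappa-l)\ell_*.
\]
Then $\widehat\omega$ is a K\"ahler form in $L_\kappa$ with
$\widehat\omega\leq C\kappa\Omega$. The functions $q\leq p$ are smooth on
$X$, and $\omega_k+\ddc p=\widehat\omega+(k-\kappa)[H]$. By
Lemma~\ref{lem:geometry}(c),
\[
 p\leq C_l+C\kappa\log(2+\hr)-(1-\kappa/k)\hr^2.
\]
If $\kappa>k/2$, then $\hr^2\leq2\kappa$. Hence in all cases
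\[
 p\leq C_l+C\kappa\log\kappa-\hr^2/4\leq T^{3/4}-\hr^2/4.
\]
For $s\geq s_0=2T^{3/4}$, the set $W_s=\{\varphi+s<p\}$ is therefore
contained in $W$. Put
\[
 m(s)=\int_{W_s}\omega_\varphi^n,\qquad
 Q(s)=\int_{W_s}(p-\varphi-s)\,\omega_\varphi^n=\int_s^\infty m.
\]

Suppose $m(s)>0$, and let $\lambda=(m(s)/V_\kappa)^{1/n}<1$. By \cite{Ko}
there is a continuous $\widehat\omega$-psh function $u$ with $\sup u=0$
and $\lambda^n(\widehat\omega+\ddc u)^n=\mathbf 1_{W_s}\omega_\varphi^n$.
The function $p+\lambda u$ is $\omega_k$-psh. On $W_s$ its
Monge--Amp\`ere measure is at least
$\omega_\varphi^n+(1-\lambda)^n\widehat\omega^n$. The open set
$\{\varphi+s<p+\lambda u\}$ lies in $W_s$, so it is empty by the
comparison principle, applied to a truncation of $p+\lambda u$ from
below. Thus
\[
 Q(s)\leq\lambda\int_{W_s}(-u)\,\omega_\varphi^n.
\]
Since $u/C\kappa$ is $\Omega$-psh, Tian's estimate \cite{Tian} gives
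$\int e^{-cu/\kappa}\Omega^n\leq C$. Apply \eqref{eq:young} with
$a=-cu/\kappa+\log(\Omega^n/\omega_k^n)$. By Lemmas~\ref{lem:geometry}(c)
and~\ref{lem:far}(b),
\[
 \frac c\kappa\int_{W_s}(-u)\,\omega_\varphi^n
       \leq T+C+C\int_W\log(2+\hr)\,\omega_\varphi^n\leq CT.
\]
As $\lambda\kappa\leq Cm(s)^{1/n}$, we obtain $Q\leq CT(-Q')^{1/n}$ almost
everywhere. So $(Q^{1-n})'\geq(CT)^{-n}$ as long as $Q>0$. From now on
let $s=s_0+\eps T$, which we may assume is at most $2\eps T$.
Integration gives
\begin{equation}\label{eq:tail}
 Q(s)\leq C\eps^{-1/(n-1)}T\leq CT/\eps.
\end{equation}

\subsubsection*{The envelope and its entropy}
Let $\psi$ be the largest $\omega_l$-psh function below
$\min\{0,\varphi+s-q\}$. The second obstacle tends to $+\infty$ along $H$,
so we may make it smooth on $M$ without changing the minimum. By
\cite{DR}, $\ddc\psi$ is bounded. The measure
$\omega_\psi^n=(\omega_l+\ddc\psi)^n$ vanishes off the contact sets. It
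equals $\omega_l^n$ almost everywhere on $\{\psi=0\}$, and it equals
$\omega_\varphi^n$ almost everywhere on
$Z=\{\psi=\varphi+s-q<0\}$. Since $q\leq p$, we have $Z\subset W_s$ and
\begin{equation}\label{eq:psi}
 -\E(\psi)\leq\int(-\psi)\,\omega_\psi^n\leq Q(s)\leq CT/\eps.
\end{equation}
Using $x\log x\leq h(x)+x$ and $\mu_k/\mu_l=\omega_k^n/\omega_l^n$, we also
get
\[
 \Ent_\mu(\psi)\leq C_l+\int_Z\log\frac{\omega_\varphi^n}{\mu_l}\,
       \omega_\varphi^n
 \leq C_l+\Ent_\mu(\varphi)+C_l\int_W\log(2+\hr)\,\omega_\varphi^n.
\]
The entropy bound follows from Lemma~\ref{lem:far}(b), with $\eps/C_l$ in
place of $\eps$.

\subsubsection*{The energies on the exceptional divisors}
On $U=\{r<2\sqrt l\}$ we have $q=0$ and $\omega_l=\omega_k=\omega$. In
particular $\psi\leq\varphi+s$ on $E$, so
$\E_{[E_i]}(\psi)\leq\E_{[E_i]}(\varphi)+C\eps T$.

For the opposite bound, put $\varphi'=\varphi-T^{3/4}$. We may assume
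$\varrho_0\geq2\sqrt l$, so that $\varphi'\leq0$ on $U$ by
Lemma~\ref{lem:far}(a). On $U\cap\{\psi<\varphi'\}$ the function $\psi$
touches neither obstacle, and so $\omega_\psi^n=0$ there. Let
$\Theta=\omega_\psi^{n-1}$. On that set,
\[
 \ddc(\varphi'-\psi)\wedge\Theta=\omega_\varphi\wedge\Theta\geq0.
\]
Let $\gamma$ be a smooth convex increasing function with
$0\leq\gamma(x)\leq x_+$, and put $w=\gamma(\varphi'-\psi)$. Then
$0\leq w\leq-\psi$ and $\ddc w\wedge\Theta\geq0$ on $U$.

By Section~\ref{subsec:reference} there is a function $\Phi$ on $X$, equal
to $C_5\log r^2$ at infinity, such that $\ddc\Phi-[B]$ is smooth and
semipositive. The function $\phi=\eta_{\sqrt l}\,(\Phi-C_5\log4l)$ is
nonpositive and compactly supported in $U$, and
$\ddc\phi\geq[B]-Cl^{-1}\omega$. Integration by parts gives
\[
 0\geq\int\phi\,\ddc w\wedge\Theta=\int w\,\ddc\phi\wedge\Theta
 \geq\sum b_i\int_{E_i}w\,\Theta-\frac Cl\int_M(-\psi)\,\omega_l\wedge\Theta.
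\]
Here $\Theta$ on $E_i$ is the Bedford--Taylor measure of $\psi|_{E_i}$. To
justify the formula, approximate $\psi$ uniformly by smooth functions
whose complex Hessians are bounded and converge almost everywhere.
The last integral is at most $\int(-\psi)\omega_\psi^n$. Letting
$\gamma(x)\to x_+$ and using \eqref{eq:psi} and the concavity of
$\E_{[E_i]}$, we conclude that
\[
 \E_{[E_i]}(\varphi')-\E_{[E_i]}(\psi)
       \leq n\int_{E_i}(\varphi'-\psi)_+\,\Theta
       \leq\frac{CT}{\eps l}=C\eps T.
\]
Since $\varphi-\varphi'=T^{3/4}\leq\eps T$, the proof is complete.
\end{proof}

\section{A priori estimates and existence}\label{sec:existence}

Assume that $(X,\alpha)$ is uniformly stable. On $(M,\omega_k)$ put
$\vartheta_k=\theta_k+Ak^{-1}\omega_k$. Since $b/V_k=O(k^{-n})$, for large
$k$ we have
\[
 \Ent+\JJ_{\vartheta_k}=\MM_k+\frac b{V_k}J+\frac Ak\JJ
       \geq\MM_k+\frac A{2k}\JJ.
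\]
By Theorem~\ref{thm:coercive}, \eqref{eq:twist} and
Proposition~\ref{prop:compact}(b), this functional has a smooth
minimizer $\varphi=\varphi_k$. Comparing with the potential $0$, we find
\begin{equation}\label{eq:system}
 \omega_\varphi^n=e^F\omega_k^n,\qquad
 \Delta_\varphi F+\tr_\varphi\vartheta_k=\bar\vartheta_k=O(1/k),\qquad
 \Ent(\varphi)\leq C.
\end{equation}
Here $\Delta_\varphi$ and $\tr_\varphi$ refer to $\omega_\varphi$.

\subsection{Estimates independent of the volume}
\begin{proposition}\label{prop:estimates}
There are constants independent of $k$ such that
$C^{-1}\omega_k\leq\omega_\varphi\leq C\omega_k$ and
$|\nabla^j\omega_\varphi|_{\omega_k}\leq C_j$ for all $j$.
\end{proposition}

The differential inequalities below are those of Chen--Cheng
\cite{CC1}. Their constants depend on the background manifold, so we
arrange each step to use only its local geometry.

\begin{proof}
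By \eqref{eq:osc}, the mean oscillation of $\varphi$ is bounded on all
balls of radius at least one. Patch the means of $\varphi$ over balls of
radius $\Lambda$ with a partition of unity at that scale. The resulting
function $\widetilde\varphi$ has
$|\nabla^j\widetilde\varphi|\leq C\Lambda^{-j}$ for $j=1,2$. Fix $\Lambda$ so
that $\pm\ddc\widetilde\varphi\leq\omega_k/4$. Then
$\varphi-\widetilde\varphi$ is bounded in $L^1$ on every unit ball, and
hence is bounded above. Subtracting a constant, we obtain a function
$u\leq0$ with the same $L^1$ bounds and
\[
 \Delta_\varphi u\leq n-\tfrac34\tr_\varphi\omega_k.
\]

We work in unit coordinate balls of uniform size, with a constant
$c_0>0$ such that $c_0\ddc|z|^2\leq\omega_k/2$. We use the Alexandrov
estimate in the form given by B\l ocki \cite{Blocki}. If $w$ is smooth
and $w\leq w(0)-c_0|z|^2$ on the unit ball, there is a set $\mathcal C$ on
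which $w\geq w(0)-c_0$ and $\ddc w\leq0$, and such that
\begin{equation}\label{eq:abp}
 \int_{\mathcal C}\det(-w_{i\bar j})^2\geq c.
\end{equation}

\subsubsection*{Bounds for $u$ and $F$}
Choose a smooth function $\beta$ with $0\leq\beta(x)\leq x_+$, which is zero
for $x\leq1$ and equal to $x$ for $x\geq2$. By the entropy bound,
$\int\beta(F)e^F\omega_k^n\leq C$. By Yau's theorem we may solve
\[
 (\omega_k+\ddc\xi)^n=a_0\bigl(1+\beta(F)e^F\bigr)\omega_k^n,
 \qquad 1-C/V_k\leq a_0\leq1.
\]
The arithmetic--geometric mean inequality gives $\Delta\xi\geq-C/V_k$, so
$\|\Delta\xi\|_{L^1(M)}\leq C$. By Lemma~\ref{lem:geometry}(b),
$\xi-\av_M\xi$ is bounded in $L^1$ on every unit ball, and hence bounded
above. We may thus assume that $\xi\leq0$ and that $e^{-c_1\xi}$ has
bounded integral on every unit ball, for some $c_1>0$.

Put $\eps=\min\{1,c_1/5\}$ and $Q=F+\eps\xi-\lambda u$. For a large
constant $\lambda$,
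\[
 \Delta_\varphi Q\geq\tr_\varphi\omega_k+\eps n(a_0\beta(F))^{1/n}-C.
\]
Apply \eqref{eq:abp} to $w=Q-c_0|z|^2$ about a maximum point of $Q$. On
$\mathcal C$ we have
$0\leq-\Delta_\varphi w\leq C-\eps n(a_0\beta(F))^{1/n}$. Hence $F\leq C$
there, and $\det(-w_{i\bar j})\leq Ce^F(-\Delta_\varphi w)^n\leq C$. So
$\mathcal C$ has volume at least $c$. On $\mathcal C$ we also have
$-\lambda u\geq\max Q-C$. The $L^1$ bound for $u$ gives $\max Q\leq C$.

It follows that $F\leq C-\eps\xi$. The Monge--Amp\`ere densities of
$\varphi$ and $\xi$ are therefore bounded in $L^4$ on unit balls. Apply
\eqref{eq:abp} to $w=-u-c_0|z|^2$ about a minimum point of $u$. On
$\mathcal C$ we have $0\leq-\ddc w\leq\omega_\varphi$, so H\"older's
inequality bounds the volume of $\mathcal C$ from below. Since
$u\leq\min u+c_0$ on $\mathcal C$, we get $u\geq-C$. The same argument
gives $\xi\geq-C$, and so $F\leq C$.

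At a minimum point of $F+\lambda u$ we have $\tr_\varphi\omega_k\leq C$,
which implies $F\geq-C$ at that point. As $u$ is bounded, $F\geq-C$
everywhere.

\subsubsection*{Integral bounds for the trace}
Put $\Upsilon=\tr_{\omega_k}\omega_\varphi$, so that $\Upsilon\geq c$. Fix
$x_0\in M$. A small multiple $\rho$ of a smoothed distance from $x_0$
satisfies $\pm\ddc\rho\leq\omega_k/4$. For $p\geq2$ set
\[
 y=u+\rho,\qquad w=\log\Upsilon-p(F+\lambda y),\qquad
 P=F+\frac{p\lambda}{p-1}\,y.
\]
We have $\Delta_\varphi y\leq n-\frac12\tr_\varphi\omega_k$ and
$\Delta y\leq C\Upsilon$. The Aubin--Yau inequality reads
$\Delta_\varphi\log\Upsilon\geq\Upsilon^{-1}\Delta F-C\tr_\varphi\omega_k$. For
large $\lambda$ it follows that
\[
 \Delta_\varphi w\geq\Upsilon^{-1}\Delta P+\tr_\varphi\omega_k-C_p.
\]
Multiply by $e^{pw}\omega_\varphi^n$ and integrate over $M$. Since
$e^{pw+F}\Upsilon^{-1}=e^{(p-1)(w-P)}$, the first term on the right
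contributes
\begin{align*}
 (p-1)\int e^{(p-1)(w-P)}\bigl(|\partial P|^2
       -\operatorname{Re}\langle\partial w,\partial P\rangle\bigr)\omega_k^n
 &\geq-\frac{p-1}4\int e^{pw}\Upsilon^{-1}|\partial w|^2\,\omega_\varphi^n\\
 &\geq-\frac{p-1}4\int e^{pw}|\partial w|_\varphi^2\,\omega_\varphi^n.
\end{align*}
The left side contributes
$-p\int e^{pw}|\partial w|_\varphi^2\,\omega_\varphi^n$. Hence
$\int e^{pw}(\tr_\varphi\omega_k-C_p)\,\omega_\varphi^n\leq0$. Where
$\tr_\varphi\omega_k\leq C_p+1$, the trace $\Upsilon$ is bounded, and so
\[
 \int_Me^{pw}\omega_\varphi^n\leq C_p'\int_Me^{-p^2\lambda\rho}\omega_k^n
       \leq C_p''.
\]
Thus $\Upsilon$ is bounded in $L^p$ on every unit ball, for every $p$.

\subsubsection*{The local estimate}
On a coordinate ball, write $\vartheta_k=\ddc h_0$ with $h_0$ bounded
together with its derivatives, and put $G=F+h_0$. Then $\Delta_\varphi G$
is a bounded constant and $\Ric(\omega_\varphi)=\chi-\ddc G$, where $\chi$
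has bounded coefficients. Bochner's formula, with covariant
derivatives of $\omega_\varphi$, gives
\[
 e^{-G/2}\Delta_\varphi\bigl(e^{G/2}|\partial G|_\varphi^2\bigr)
 =\bigl|G_{ij}+\tfrac12G_iG_j\bigr|_\varphi^2+|G_{i\bar j}|_\varphi^2
 +\chi(\nabla G,\overline{\nabla G})
 +\tfrac12|\partial G|_\varphi^2\,\Delta_\varphi G.
\]
Let $\Upsilon$ now be the Euclidean trace of $\omega_\varphi$. Then
$\Delta_\varphi\Upsilon\geq-\Upsilon|G_{i\bar j}|_\varphi-C$, and
$\tr_\varphi\omega_k\leq C\Upsilon^{n-1}$. So
$Z=e^{G/2}|\partial G|_\varphi^2+\Upsilon$ satisfies
\[
 \Delta_\varphi Z\geq-C\Upsilon^{n-1}Z.
\]
The Caccioppoli inequality for the bounded function $G$ bounds $Z$ in
$L^1$ on a smaller ball, which we rescale to the unit ball.

Put $\zeta=1-|z|^2$ and $Z_1=\zeta^{8n}Z$. On the upper contact set of
$Z_1$ we have $|DZ_1|\leq2Z_1/\zeta$, and hence $|DZ|\leq CZ/\zeta$. On that
set, therefore,
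\[
 \Delta_\varphi Z_1\geq-C\Upsilon^{n-1}\zeta^{8n-2}Z
       =-C\Upsilon^{n-1}Z_1^{1-1/4n}Z^{1/4n}.
\]
The determinant of the coefficients of $\Delta_\varphi$ is bounded below.
The Alexandrov maximum principle, used as in \cite[Theorem~9.20]{GT},
gives
\[
 \sup Z_1\leq C(\sup Z_1)^{1-1/4n}\,\|\Upsilon^{n-1}\|_{L^{4n}}\,
       \|Z\|_{L^1}^{1/4n}.
\]
Hence $Z$ is bounded on the ball of radius $1/2$. The metrics are thus
uniformly equivalent, and $F$ is uniformly Lipschitz. The
$C^{2,\gamma}$ estimate of \cite{Wang} and the Schauder estimates for
\eqref{eq:system} bound all higher derivatives.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
Clearly (i) implies (ii), and (ii) implies (iii) by
Section~\ref{sec:necessity}. Assume (iii). In the proof above, $u$ and
$\nabla\widetilde\varphi$ are bounded. So, after adding constants, a
subsequence of the $\varphi_k$ converges smoothly on compact subsets of
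$X$ to a function $\varphi_\infty$. The form
$\omega_\infty=\omega+\ddc\varphi_\infty$ is K\"ahler and uniformly
equivalent to $\omega$. Since $\vartheta_k\to-\Ric(\omega)$ on compact sets,
it is scalar-flat by \eqref{eq:system}.

It remains to prove the decay. Apply the local estimate above, with
$\chi=0$, to $\omega_\infty$ on the balls $B(x,cr(x))$ rescaled to unit
size. This gives $|\nabla^j\ddc\varphi_\infty|\leq C_jr^{-j}$. In
\eqref{eq:laplace} the function $\sigma$ is now bounded, so
\[
 \int_M|\ddc\varphi_k|^2\omega_k^n=\int_M(\Delta\varphi_k)^2\omega_k^n\leq C.
\]
Hence the mean of $|\ddc\varphi_\infty|^2$ over $\{R<r<2R\}$ is
$O(R^{-2n})$. Interpolating on these annuli between the $L^2$ norm and
derivatives of high order, we obtain
$|\nabla^j\ddc\varphi_\infty|=O(r^{-\tau-j})$ for all $\tau<n$ and all $j$.
The form $\omega-\euc$ has the same decay, so $\omega_\infty$ satisfies
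\eqref{eq:ale}. \qed

\subsection{Proof of Corollary~\ref{cor:rational}}
Assume (iii). Theorem~\ref{thm:coercive} extends to potentials of finite
energy, by smooth approximation with converging entropy \cite{BDL}. If
$u$ is bounded with compact support in $X$, then
$\MM_k(u)=\MM(u)-b\av_Mu$ for large $k$, and $\av_Mu\to0$. This proves
(v). Conversely, taking slopes in (v) along the ray of
Lemma~\ref{lem:ray} gives (iii).

For large $k$, a compactly supported test configuration extends to a
semiample test configuration for $(M,L_k)$. Its potential $\varphi$ has
supremum zero, and $\MA(\varphi)$ is carried by $v_0$ and finitely many
valuations centered in $E$. Also $\Ent(\varphi)=\sA(\XX,\LL)$ and
$\E_K(\varphi)=K\cdot(\LL^n-\alpha^n)$. So (iii) implies (iv), by (N2)
and Lemma~\ref{lem:local}.

For the converse we may assume that $\delta_0<1$ and that the $t_j$ are
positive and rational. Choose an equivariant modification
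$\mathcal W\to M\times\PP^1$ over $E\times\{0\}$, with $\mathcal W$ smooth
and $\mathcal W_0$ of simple normal crossings, such that each $v_j$
corresponds to a component $\mathcal F_j$ of $\mathcal W_0$, of
multiplicity $m_j$. For integers $c>\max t_j$ and $k\gg0$, the class
\[
 \LL=L_k-\sum t_jm_j\mathcal F_j+c\,\mathcal W_0
\]
is big. The base ideal of $m\LL$, for $m$ divisible, is trivial outside
the preimage of $E\times\{0\}$. Indeed, the sections of $mL_k$ multiplied
by the $mc$-th power of the coordinate on $\CC$ generate it away from
$\mathcal W_0$. The sections of $mkH$ vanishing to order $Cm$ along
$\Sigma$ generate it on the rest of $\mathcal W_0$.

The normalized blow-ups $\XX_m$ of these ideals, with the free parts
$\LL_m$, therefore define compactly supported test configurations. Their
potentials $\varphi_m$ increase to $P(t)$ along a divisible sequence, and
so converge strongly. Trusiani proved that the Fujita approximation of
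a big line bundle by its base ideals is special, which here means that
$K_{\XX_m/\mathcal W}\cdot\LL_m^n\to0$ \cite[Theorem~B and its proof]{Tru}.
Let $A_{\mathcal W}\leq A_M$ be the continuous function defined by the log
discrepancy divisor of $\mathcal W$. The reduced central fiber of $\XX_m$
is at most the pullback of that of $\mathcal W$, so
\[
 \Ent(\varphi_m)\leq\int A_{\mathcal W}\,\MA(\varphi_m)
       +K_{\XX_m/\mathcal W}\cdot\LL_m^n.
\]
Hence $\limsup\Ent(\varphi_m)\leq\Ent(P(t))$. The inequality
$(1-\delta_0)\Ent+\E_K\geq0$ thus passes from $\varphi_m$ to $P(t)$, and
(iii) follows. \qed

\subsection{Proof of Corollary~\ref{cor:local}}
The colength of $\mathfrak a_p(t)$ is a sum of contributions from the
points of $\Sigma$, each of which depends only on the modification near
that point. The same is then true of $\VV$, $\sA$ and $\sM$. So
$(X,\alpha)$ is uniformly stable if and only if every $(X_y,\alpha_y)$
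is, and Theorem~\ref{thm:main} applies. \qed

\section{The numerical criterion for surfaces}

Let $n=2$. We first reduce uniform stability to an inequality for paths
of divisors on $X$ itself. We then show by compactness that strict
positivity is already uniform. The integral formula for $\sA$ used below
is a local case of Xia's formula for the non-Archimedean entropy
\cite{Xia}.

Let $\mathscr P$ be the set of effective divisors $D=\sum d_iE_i$ for
which all the numbers $p_i=(\alpha-D)\cdot E_i$ are nonnegative. Put
$a(D)=\sum_{d_i>0}p_i$, so that $g(D)=a(D)-K\cdot D$.

\begin{lemma}\label{lem:paths}
The pair $(X,\alpha)$ is uniformly stable with constant $\delta_0$ if and
only if
\begin{equation}\label{eq:paths}
 \int_0^1g(D(s))\,ds\geq\delta_0\int_0^1a(D(s))\,ds
\end{equation}
for every admissible path.
\end{lemma}

\begin{proof}
Given a test datum, choose a smooth modification $\rho:X'\to X$ over $E$
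which contains the $F_j$, and let $D_s$ be as in (N2). Let $D_s^+$ be the
smallest divisor over $\Sigma$ with $D_s^+\geq D_s$ such that
$P_s=\alpha-D_s^+$ is nef over $Y$. By minimality, its coefficients are
convex and nonincreasing in $s$, and $P_s\cdot F=0$ for every component
$F$ of $D_s^+-D_s$. For large $k$, the class $P_s+kH$ is the positive part
of the Zariski decomposition of $L_k-D_s$. The differential of the
volume is twice the intersection with the positive part, so
\begin{equation}\label{eq:surface}
 \sA=2\int_0^\infty\sum_{F\subset\supp D_s^+}A_X(\ord_F)\,P_s\cdot F\,ds,
 \qquad
 \partial_K\VV=2\int_0^\infty K\cdot\rho_*D_s^+\,ds.
\end{equation}

Put $D=\rho_*D_s^+$. Then $D\in\mathscr P$, and $D_s^+\geq\rho^*D$ by the
negativity lemma. Since $D_{\mathrm{red}}$ has normal crossings,
$\ord_F(D_{\mathrm{red}})\leq A_X(\ord_F)$ for every $F$. Therefore
\[
 a(D)=P_s\cdot\rho^*D_{\mathrm{red}}
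       \leq\sum_{F\subset\supp D_s^+}A_X(\ord_F)\,P_s\cdot F.
\]
After reversing and rescaling the parameter, $\rho_*D_s^+$ is either zero
or an admissible path. Hence \eqref{eq:paths} implies
$(1-\delta_0)\sA\geq\partial_K\VV$, which is uniform stability.

Conversely, let $D$ be a piecewise linear admissible path. Each nonzero
coefficient of $D(1-s)$ is a maximum of finitely many functions
$(t_j-s)_+/c_j$ with distinct $c_j>0$. So $D(1-s)=D_s=D_s^+$ for a test
datum on $X$ with real $c_j$. By Lemma~\ref{lem:local} and
\eqref{eq:surface}, uniform stability gives \eqref{eq:paths} for $D$. A
general admissible path is a uniform limit of its piecewise linear
interpolations. If the nodes include the last zero of each coefficient,
the interpolation has the same support as $D(s)$ for every $s$, and both
integrals converge.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:surfaces}]
Let $m_0=\min_i\alpha\cdot E_i$. For nonzero $D\in\mathscr P$, both $a(D)$
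and $g(D)$ are at least $m_0-C|D|$. In particular $\int a>0$ on every
admissible path. So the condition is necessary, by
Theorem~\ref{thm:main} and Lemma~\ref{lem:paths}.

For the converse, note that $a$ and $g$ are lower semicontinuous on
$\mathscr P$. If $d_i=0$, then $0\leq p_i\leq\alpha\cdot E_i$. Hence
$g(D)=\sum_i(1+a_i)p_i+O(1)$ on $\mathscr P$. Since $a_i>-1$ and the
intersection form is nondegenerate,
\begin{equation}\label{eq:growth}
 a(D)+|D|\leq C\,g(D)+C.
\end{equation}
To prove \eqref{eq:paths}, it is thus enough to bound $\int_0^1g$ below by
a positive constant on the admissible paths with $D(s)\neq0$ for all
$s>0$. The other paths are reduced to these by an affine change of
parameter, as $a(0)=g(0)=0$.

Suppose that $\int_0^1g(D^j)\to0$ for a sequence of such paths. By
\eqref{eq:growth} and convexity, a subsequence converges locally
uniformly on $[0,1)$ to a convex path $D$ in $\mathscr P$ with $D(0)=0$.
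Let $s_0=\sup\{s:D(s)=0\}$. For $0<s<s_0$ we have
$\liminf g(D^j(s))\geq m_0$. Since $g$ is bounded below, Fatou's lemma
gives
\[
 0\geq m_0s_0+\int_{s_0}^1g(D(s))\,ds.
\]
Thus $s_0<1$. If $D$ is bounded, its restriction to $[s_0,1]$ is an
admissible path after reparametrization, and the last integral is
positive by hypothesis. If $D$ is unbounded, then $g(D(s))>0$ on some
interval $[s_1,1)$ with $s_1>s_0$, by \eqref{eq:growth}, and the integral
over $[s_0,s_1]$ is positive by hypothesis. Both cases give a
contradiction. So $(X,\alpha)$ is uniformly stable, and
Theorem~\ref{thm:main} applies.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:all}]
The divisor $N$ is effective, and $(K+N)\cdot E_i\leq0$ for all $i$, with
equality when $n_i>0$. Suppose that all $n_i\leq1$. For $D\in\mathscr P$
we have $-K\cdot D\geq N\cdot D$, and $D\cdot E_i\geq0$ when $d_i=0$. Hence
\[
 g(D)\geq\sum_{d_i>0}\bigl((1-n_i)p_i+n_i\,\alpha\cdot E_i\bigr)\geq0.
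\]
Also $g(D)>0$ for small nonzero $D$. Theorem~\ref{thm:surfaces} applies to
every $\alpha$.

Suppose now that $n_j>1$. As in Odaka's obstruction \cite{Odaka}, we use
a contraction which is not log canonical. Let $Z$ be the connected
component of $\supp N$ containing $E_j$. Let $D$ be the divisor supported
on $Z$ with $D\cdot E_j=-1$ and $D\cdot E_i=0$ for the other components of
$Z$. By negative definiteness and connectedness, all its coefficients
on $Z$ are positive. We have $K\cdot D=-N\cdot D=n_j$. Any positive areas
of the $E_i$ define a K\"ahler class. Choose $\alpha$ with
$\alpha\cdot E_i>D\cdot E_i$ for $E_i\not\subset Z$ and with
$\alpha\cdot Z<(n_j-1)/2$. The path $sD$ is admissible, and
\[
 \int_0^1g(sD)\,ds=\alpha\cdot Z+\frac{1-n_j}2<0.
\]
By Theorem~\ref{thm:surfaces}, this class contains no scalar-flat ALE
metric.
\end{proof}

\end{document}
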